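\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\re}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title{The Nontrapping Condition Does Not Imply Smoothing for Schr\"odinger Equations with Variable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge2$ we construct a Schr\"odinger operator on $\re^n$ whose geodesics are all arbitrarily close in direction to straight lines, but whose fundamental solution is nowhere locally square integrable at any time $t\ne0$. Kato's local smoothing estimate and the Strichartz estimates fail as well. The coefficients converge to the Euclidean ones and all their derivatives are $O(|x|^{-1})$. Hence the nontrapping condition, which Doi proved to be necessary for local smoothing, is not sufficient, and the hypothesis $\nabla a_{jk}=o(|x|^{-1})$ in his sufficiency theorem is optimal. The proof uses quantum reflection to build closed waveguides which high frequency waves follow and geodesics do not.
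\end{abstract}

\section{Introduction}

Let $n\ge2$. This paper concerns the evolution $e^{-itH}$ on $L^2(\re^n)$ generated by
\[
H=-\frac12\sum_{j,k=1}^n\pa_{x_j}a_{jk}(x)\pa_{x_k},
\]
where $a(x)=(a_{jk}(x))$ is a smooth, real, positive definite symmetric matrix.

\begin{ass}\label{ass}
For every $\mu<1$ and every multi-index $\alpha\neq0$,
\[
|a(x)-I|\le C_\mu\jap{x}^{-\mu},\qquad |\pa^\alpha a(x)|\le C_\alpha\jap{x}^{-1}.
\]
\end{ass}

Then $H$ is self-adjoint with domain $H^2(\re^n)$. Its fundamental solution $E(t,x,x')$ is the distribution kernel of $e^{-itH}$.

The theory of this equation rests on the principle that singularities travel with infinite speed along the geodesics of the metric $g=a^{-1}$. If $g$ is nontrapping, i.e., if every geodesic escapes to infinity, singularities should leave at once. One therefore expects $E$ to be smooth for $t\ne0$, and one expects Kato's estimate
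\begin{equation}\label{kato}
\int_0^T\norm{\chi e^{-itH}u}_{H^{1/2}}^2\,dt\le C\norm{u}^2,\qquad \chi\in C_0^\infty(\re^n).
\end{equation}
We show that both conclusions can fail, even under the following much stronger condition on the geodesics.

\begin{defn}
A metric is {\it $\e$-straight}\/ if each of its unit speed geodesics satisfies $|\dot x(\tau)-\dot x(0)|\le\e$ for all $\tau\in\re$.
\end{defn}

For small $\e$ and $g$ close to $I$, such a metric is nontrapping, and the geodesic segments joining two bounded sets have bounded length. So at high energy no classical trajectory joins these sets in a given time $t\neq0$.

\begin{thm}\label{thm1}
Let $n\ge2$ and $0<\e\le1/100$. There are coefficients $a$ satisfying Assumption~\ref{ass} such that:
\begin{enumerate}
\item[\rm(i)] $|\pa^\alpha(a-I)|\le\e$ for $|\alpha|\le1/\e$, and $g=a^{-1}$ is $\e$-straight.
\item[\rm(ii)] For every $t\ne0$ and all nonempty open sets $U,V\subset\re^n$, the operator $1_Ve^{-itH}1_U$ is not compact. In particular, $E(t,\cdot,\cdot)\notin L^2(V\times U)$.
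\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
For this $H$, any $t\ne0$ and any ball $U$, there is $u\in L^2(U)$ such that $e^{-itH}u\notin H^\sigma(V)$ for every $\sigma>0$ and every ball $V$.
\end{cor}

\begin{rem}
Let $H_0=-\frac12\triangle$. Ito and Nakamura \cite{IN} proved that $W(t)=e^{itH_0}e^{-itH}$ is a Fourier integral operator if $g$ is nontrapping and $\pa^\alpha(a-I)=O(\jap{x}^{-\mu-|\alpha|})$ with $\mu>1$. In that case $W(t)$ transforms wave front sets by the classical scattering map. In Corollary~\ref{cor}, $W(-t)^{-1}$ takes the smooth function $e^{-itH_0}u$ to a nowhere smooth one. Thus no bijection of phase space describes its action on singularities.
\end{rem}

The time averaged estimates fail too.

\begin{thm}\label{thm2}
The operator in Theorem~\ref{thm1} can be chosen so that, for every $T>0$:
\begin{enumerate}
\item[\rm(i)] The estimate \eqref{kato} is false whenever $\chi(0)\ne0$.
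\item[\rm(ii)] The estimate $\norm{e^{-itH}u}_{L^p([0,T];L^q(\re^n))}\le C\norm u$ is false for all $1\le p\le\infty$ and $2<q\le\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
The rate $\jap x^{-1}$ is optimal in Theorem~\ref{thm2}(i). By a theorem of Doi \cite{D1} (see also \cite[Section 2]{KPRV}), \eqref{kato} holds if $a$ is bounded with all derivatives, uniformly elliptic and nontrapping, and $\nabla a=o(|x|^{-1})$. We do not decide whether \eqref{kato} can fail in our class with $H^{1/2}$ replaced by $H^\sigma$, $0<\sigma<1/2$.
\end{rem}

The idea is as follows. A perturbation with gradient $O(1/L)$ can cancel the centrifugal force along a circle of radius $L$. A further perturbation of size $O(L^{-2})$ acts on waves of frequency comparable to $L$ as a transverse potential, and their transverse motion is not semiclassical. We take this potential strictly monotone, so that every geodesic slides off after a small fraction of a turn. A wave, however, is almost totally reflected by a steep downward step, and it goes around many times. We use a sparse sequence of such guides, all passing near the origin.

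Section~2 treats the transverse problem. Section~3 defines one guide, and Section~4 describes the waves in it. Theorems~\ref{thm1} and \ref{thm2} are proved in Sections~5 and 6. The geodesics are studied in Appendix~A.

\medskip

For the flat metric with a potential, smoothness of $E$ was studied by Fujiwara \cite{Fu} and Yajima \cite{Y}. Yajima found that $E$ is nowhere $C^1$ for superquadratic potentials on the line, where classical particles of high energy return quickly. For variable coefficients, Craig, Kappeler and Strauss \cite{CKS} proved smoothing along nontrapped geodesics. Hassell and Wunsch \cite{HW}, Nakamura \cite{Na1,Na2} and Ito and Nakamura \cite{IN} then described the singularities completely in terms of classical scattering.

Doi \cite{D2} showed that trapping destroys \eqref{kato} on any complete manifold, and Taira \cite{T} gave a trapping metric with nonsmooth $E$. The results in the opposite direction make an additional assumption at infinity, such as asymptotic flatness or the existence of a suitable convex function \cite{D1,D3,D4}. Our theorems show that an assumption of this kind is really needed. Classical escape was known to be compatible with quantum confinement when the curvature is unbounded \cite{DL} or the coefficients are rough \cite{CZ}. We know of no earlier counterexample to \eqref{kato} in which all derivatives of the coefficients are bounded and geodesics spend a uniformly bounded time in each compact set.

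Confinement by a downward step is a known effect, analyzed by Garrido, Goldstein, Lukkarinen and Tumulka \cite{GGLT}. Flat plateaus of an effective potential also occur in Christianson's work on degenerate trapping \cite{C}. Our approximate solutions are of the usual paraxial type, and the use of a sequence of structures tuned to increasing frequencies appears, for example, in \cite{CZ}.

\medskip

We write $\norm\cdot$ for the $L^2$-norm with Lebesgue measure, $|\cdot|$ for the operator norm of a matrix, $B(x,r)$ for an open Euclidean ball, and $B(r)=B(0,r)$. We fix an even $\zeta\in C_0^\infty((-2,2))$ which equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Transverse variables are denoted by $\eta=(y,z)\in\re\times\re^{n-2}$. If $n=2$, the variable $z$ and all factors depending on it are omitted.

\section{Quasimodes for monotone potentials}

\begin{lem}\label{lemQ}
Let $0<\delta\le1/10$. There exist $D\ge2/\delta$ and a real $w\in C^\infty(\re^{n-1})$ such that
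\begin{equation}\label{slope}
\pa_yw\ge\delta^{-2}\ \text{ everywhere},\qquad \pa_yw\ge D\delta^{-2}\ \text{ if }|y|\ge1,
\end{equation}
and the following holds. For each $\nu\in[\delta,1/\delta]$ there are $\mathcal E_\nu\in\re$ and $\varphi_\nu\in H^2(\re^{n-1})$, depending continuously on $\nu$, with $\norm{\varphi_\nu}=1$, $\supp\varphi_\nu\subset\{|\eta|\le D/2\}$ and
\begin{equation}\label{quasi}
\norm{(-\tfrac12\triangle-\nu^2w-\mathcal E_\nu)\varphi_\nu}\le\delta,\qquad
\norm{\varphi_\nu}_{L^2(|\eta|\ge\delta)}\le\delta.
\end{equation}
\end{lem}

\begin{proof}
We choose a small $\rho\in(0,\delta/2)$, then a large $D$, then a large $M$. All limits below are uniform in $\nu$. Given $D$, take a smooth $w_0(y)$ which satisfies \eqref{slope} and equals $\delta^{-2}y$ for $|y|\le1/2$. Let $m(y)=0$ for $|y|\le\rho$ and $m(y)=\operatorname{sgn}y$ otherwise. We begin with the discontinuous function
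\[
w(y,z)=w_0(y)+Mm(y)-|z|^2/(2\rho^2).
\]
Put $\mathcal E=\pi^2/(8\rho^2)$, $d=\pi/(2\rho^{3/2})$ and $k_\pm=\sqrt{2(\nu^2M\pm\mathcal E)}$. Let $\beta$ be smooth, equal to $1$ near $-\rho$ and to $0$ near $\rho$, and set
\[
\psi(y)=\begin{cases}
dk_-^{-1}e^{k_-(y+\rho)},&y<-\rho,\\
\rho^{-1/2}\cos(\pi y/2\rho)+dk_-^{-1}\beta(y),&|y|\le\rho,\\
-dk_+^{-1}\sin(k_+(y-\rho)),&y>\rho.
\end{cases}
\]
The values and first derivatives match at $\pm\rho$, so $\psi\in H^2_{loc}$, and
\[
(-\tfrac12\pa_y^2-\nu^2Mm-\mathcal E)\psi=dk_-^{-1}(-\tfrac12\beta''-\mathcal E\beta)1_{[-\rho,\rho]}.
\]
For $|y|>\rho$ we have $|\psi|\le d/k_-$ and $|\psi'|\le d$. Let $\psi_D=\zeta(8y/D)\psi$. As $M\to\infty$, $\psi_D$ tends in $L^2$ to the unit vector $\rho^{-1/2}\cos(\pi y/2\rho)1_{[-\rho,\rho]}$, and
\[
\limsup_{M\to\infty}\norm{(-\tfrac12\pa_y^2-\nu^2(w_0+Mm)-\mathcal E)\psi_D}\le\delta^{-4}\rho+CdD^{-1/2}.
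\]
The first term comes from $w_0$ on $[-\rho,\rho]$. The second comes from the product of $\psi'$ with the derivative of the cutoff.

Let $G_\nu(z)$ be the normalized multiple of $e^{-\nu|z|^2/(2\rho)}$. It is an eigenfunction of $-\frac12\triangle_z+\nu^2|z|^2/(2\rho^2)$ with eigenvalue $(n-2)\nu/(2\rho)$. Its mass outside $\{|z|\le\delta/2\}$ tends to zero with $\rho$. For fixed $\rho$, the errors caused by multiplying it by $\zeta(8|z|/D)$ tend to zero as $D\to\infty$.

Now let $\varphi_\nu$ be the normalization of $\psi_D(y)G_\nu(z)\zeta(8|z|/D)$, and let $\mathcal E_\nu=\mathcal E+(n-2)\nu/(2\rho)$. Choosing $\rho,D,M$ in this order gives \eqref{quasi} with $\delta/2$ on the right-hand sides. Finally, replace $m$ by a smooth nondecreasing function which differs from it only on a set of small measure. Since $\psi_D$ is bounded uniformly in $\nu$, the additional error is at most $\delta/2$ if this measure is small enough. The resulting $w$ is smooth and satisfies \eqref{slope}.
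\end{proof}

\section{Construction of a waveguide}

A guide depends on the following data:
\begin{itemize}
\item a number $R\ge1$, from which we define $\theta=1/(10R)$ and the unit vector $v=(\cos\theta,\sin\theta,0,\dots,0)$;
\item a number $\delta\in(0,1/10]$, together with $D$ and $w$ from Lemma~\ref{lemQ};
\item two points $c_\pm\in\re^{n-1}$ with $|c_\pm|\le1/\delta$;
\item a number $R'\ge R+3D$, from which we define $\Lambda=(R'+3D)/\sin\theta$.
\end{itemize}
The radius $L$ is chosen last. In Sections~3 and 4 and in Appendix~A, $O(\cdot)$ and $o(\cdot)$ refer to $L\to\infty$ with the data fixed. The constants $C$, $C_\alpha$ there do not depend on the data.

We need a smooth closed convex curve $\gamma(s)$, $s\in\re/\ell\mathbb Z$, in the $(x_1,x_2)$-plane, parametrized counterclockwise by arclength. Writing its curvature as $\kappa=\omega/L$, we require:
\begin{enumerate}
\item[(a)] $0\le\omega\le1$, $|\omega^{(j)}|\le C_jD^{-j}$, and $\omega=1$ outside three intervals of length at most $5\Lambda$;
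\item[(b)] $\gamma(s)=sv$ for $|s|\le\Lambda$;
\item[(c)] $|x_2|\ge\Lambda\sin\theta$ at all points of $\gamma$ where $\omega\ne0$.
\end{enumerate}

To construct it, start in the direction $e_1$ with $\omega=1$. Lower $\omega$ to $0$ over a length $D$, at the place that makes the direction equal to $v$ afterwards. Go straight for a length $2\Lambda$, and raise $\omega$ to $1$ over a length $D$. Later lower it again over a length $D$, so that the final direction is $-e_1$. All this is possible for large $L$. If $\phi$ is the direction angle, then $\int\omega\cos\phi\,ds=L\int_0^\pi\cos\phi\,d\phi=0$. So the horizontal displacement is $\int(1-\omega)\cos\phi\,ds$, which is within $3D$ of $2\Lambda\cos\theta$ and hence positive. Continue straight to the vertical line through the starting point, and add the mirror image in that line. Then translate the midpoint of the first straight piece to the origin. Properties (a) and (b) are clear, and (c) holds because $x_2$ is monotone on each half of the curve. We also have
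\[
2\pi L\le\ell\le2\pi L+O(1),\qquad |\gamma(s)|\le2L+O(1).
\]

Let $N(s)$ be the outer unit normal. Since $0\le\kappa\le1/L$, the formula
\[
x=\gamma(s)+yN(s)+(0,0,z)
\]
gives coordinates on $\{y>-L\}$, where $y$ is the signed distance from $(x_1,x_2)$ to $\gamma$. The Euclidean metric is $J_0^2ds^2+|d\eta|^2$ with $J_0=1+\kappa y$. For $|s|\le\Lambda$ these coordinates agree with a Cartesian system, which we write as $x=sv+\eta$.

For $0\le s\le\ell$ put $c(s)=c_++(c_--c_+)s/\ell$. Let $Z(\eta)=\zeta(y/D)\zeta(|z|/D)$ and define
\begin{equation}\label{metric}
g^\sharp=J^2ds^2+|d\eta|^2,\qquad
J=1+\kappa(s)\Bigl[(1-Z)y+Z\,\frac{w(\eta-c(s))}{L}\Bigr].
\end{equation}
This is the Euclidean metric outside the tube $\Omega=\{|y|\le2D,\ |z|\le2D\}$, and we extend it as such to $\re^n$. The jump of $c$ at $s=0$ does no harm, since $\kappa$ vanishes nearby.

\begin{lem}\label{lemG}
For large $L$, $g^\sharp$ is a smooth metric and:
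\begin{enumerate}
\item[\rm(i)] $\Omega\subset B(3L)$ and $\supp(g^\sharp-I)\subset\Omega\cap\{|x_2|>R'\}$.
\item[\rm(ii)] $|g^\sharp-I|\le CD/L+O(L^{-2})$, and $|\pa_x^\alpha g^\sharp|\le C_\alpha/L+O(L^{-2})$ for each $\alpha\ne0$.
\item[\rm(iii)] $\pa_yJ\ge\kappa(s)\min\{1,\,L^{-1}(\pa_yw)(\eta-c(s))\}\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the bound on $|\gamma|$ and from (c). For (ii) we write
\[
g^\sharp-I=(J^2-J_0^2)\,ds^2,\qquad J-J_0=-L^{-1}\omega Zy+L^{-2}\omega Z\,w(\eta-c(s)).
\]
The derivatives of order $j$ of $\omega Zy$ in $(s,\eta)$ are bounded by $C_jD^{1-j}$. On $\Omega$, the first derivatives of $(s,\eta)$ with respect to $x$ are bounded by $2$, and the higher ones are $O(1/L)$. This gives (ii).

The $y$-derivative of the bracket in \eqref{metric} is
\[
(1-Z)+ZL^{-1}\pa_yw+(\pa_yZ)(L^{-1}w-y).
\]
On $\supp\pa_yZ$ we have $y\,\pa_yZ\le0$, and $|y|\ge D\ge|w|/L$ for large $L$. So the last term is nonnegative, which proves (iii).
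\end{proof}

\section{Propagation of wave packets}

In addition to the data of Section~3, we fix a smooth metric $g'$ with $\supp(g'-I)\subset B(R/2)$, and $f\in C_0^\infty(\re)$ with $\norm f=1$. Let $f_t=e^{it\pa^2/2}f$. We choose $S\ge1$ so large that $F_t=\zeta(\cdot/S)f_t$ satisfies
\begin{equation}\label{F}
\norm{F_t-f_t}\le\delta,\qquad \norm{i\pa_tF_t+\tfrac12F_t''}\le\delta\qquad(0\le t\le1/\delta).
\end{equation}
Put $s_0=R+2S+1$. This number does not depend on $R'$, and we assume $R'\ge s_0+2S$.

In this section $H$ is any operator whose coefficients have bounded derivatives of all orders and satisfy
\begin{equation}\label{class}
|\pa^\alpha(a-I)|\le\tfrac12\quad(|\alpha|\le1),\qquad a^{-1}=g'+g^\sharp-I\ \text{ on }B(20L).
\end{equation}
The frequency is $\lambda=\nu L$ with $\nu\in[\delta,1/\delta]$. {\it All error terms are uniform in $H$ and $\nu$.} We set
\[
\xi=\lambda(c_--c_+)/\ell,\qquad \Phi(\eta)=e^{i\xi\cdot\eta}\varphi_\nu(\eta),\qquad t_*=(\ell-2s_0)/\lambda.
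\]
Note that $|\xi|\le\delta^{-2}$. In the Cartesian coordinates $x=sv+\eta$ we define the packets
\[
\Psi(h,\sigma,c)=e^{i\lambda s}h(s-\sigma)\Phi(\eta-c),\qquad h\in L^2(\re).
\]

\begin{lem}\label{lemLap}
Let $t_0\ge0$ and $t_0+t_*\le1/\delta$. For $0\le t\le t_*$ define, in the coordinates along $\gamma$,
\[
\tilde u(t)=e^{i\lambda s-it(\lambda^2/2+\mathcal E_\nu-|\xi|^2/2)}F_{t_0+t}(s-s_0-\lambda t)\,\Phi(\eta-c(s)).
\]
Then, uniformly in $t$ and $t_0$,
\begin{equation}\label{during}
\norm{e^{-itH}\Psi(f_{t_0},s_0,c_+)-\tilde u(t)}\le\delta+2\delta t+o(1).
\end{equation}
Moreover, for some $\vartheta\in\re$,
\begin{equation}\label{lap}
\norm{e^{-it_*H}\Psi(f_{t_0},s_0,c_+)-e^{i\vartheta}\Psi(f_{t_0+t_*},-s_0,c_-)}\le2\delta(1+t_*)+o(1).
\end{equation}
\end{lem}

\begin{proof}
On $\supp\tilde u(t)$ we have $R+1\le s\le\ell-R-1$ and $|\eta|\le D$. This set does not meet $B(R)$, so the metric there is $g^\sharp$, with $Z=1$. Since $dx=J_0\,ds\,d\eta$,
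\[
H=-\frac1{2J^2}\pa_s^2-\frac12\triangle_\eta-\frac{\pa_s(J_0J^{-2})}{2J_0}\pa_s-\frac{\kappa}{2J_0}\pa_y
\]
on this set. Here, with $w$ evaluated at $\eta-c(s)$,
\[
J^{-2}=1-2L^{-2}\omega w+O(L^{-4}),\qquad \pa_s(J_0J^{-2})=O(L^{-1}|\omega'|)+O(L^{-2}).
\]
Write $\tilde u=e^{i\lambda s-i\lambda^2t/2}A$. The $H^2$-norm of $A$ in $(s,\eta)$ is $O(1)$. Therefore
\begin{equation}\label{paraxial}
\begin{split}
&e^{-i\lambda s+i\lambda^2t/2}(i\pa_t-H)\tilde u\\
&\qquad=\bigl(i\pa_t+i\lambda\pa_s+\tfrac12\pa_s^2+\tfrac12\triangle_\eta+\nu^2w\bigr)A+r_1+r_2,
\end{split}
\end{equation}
where $\norm{r_1}=O(1/L)$ and $|r_2|\le O(1)\,1_{\{\omega<1\}}|A|$. The term $r_2$ collects $\nu^2(\omega-1)wA$ and the contribution of $\omega'$. The $s$-support of $A$ has length at most $4S$ and moves with speed $\lambda$. By (a) it meets $\{\omega<1\}$ for a total time $O(1/L)$. Hence $\int_0^{t_*}\norm{r_2}\,dt=O(1/L)$.

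We have $\lambda c'=\xi$, $c'=O(1/L)$, and
\[
(-i\xi\cdot\nabla+\tfrac12\triangle)\Phi=e^{i\xi\cdot\eta}(\tfrac12\triangle+\tfrac12|\xi|^2)\varphi_\nu.
\]
So, apart from a factor of modulus one and an error $O(1/L)$ in $L^2$, the main term of \eqref{paraxial} is
\[
(i\pa_tF+\tfrac12F'')\,\varphi_\nu-F\,(-\tfrac12\triangle-\nu^2w-\mathcal E_\nu)\varphi_\nu,
\]
with the arguments as in $\tilde u$. By \eqref{quasi}, \eqref{F} and $J_0=1+O(1/L)$, its norm is at most $2\delta+o(1)$. Duhamel's formula gives
\[
\norm{e^{-itH}\tilde u(0)-\tilde u(t)}\le2\delta t+o(1).
\]
At $t=0$ and $t=t_*$ the support of $\tilde u$ lies along the straight piece (b), and there $c(s)=c_++O(1/L)$ and $c(s)=c_-+O(1/L)$, respectively. Thus $\tilde u(0)$ and $\tilde u(t_*)$ are within $\delta+o(1)$ of $\Psi(f_{t_0},s_0,c_+)$ and $e^{i\vartheta}\Psi(f_{t_0+t_*},-s_0,c_-)$. Both claims follow.
\end{proof}

The passage through $B(R)$ takes a time $O(1/\lambda)$ and is governed by geometric optics. For $x\notin\supp(g'-I)$, let $X_\tau(x)$ be the $g'$-geodesic with initial point $x$ and initial velocity $v$.

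\begin{lem}\label{lemShort}
Fix $\tau\in\re$, a compact set $Q$ disjoint from $\supp(g'-I)$, and a compact set $\mathcal K\subset L^2(Q)$. Let $Q^*$ be the union of the sets $X_{\tau'}(Q)$ for $\tau'$ between $0$ and $\tau$, and suppose $Q^*\subset B(R')$. Then the following hold uniformly for $\psi\in\mathcal K$.
\begin{enumerate}
\item[\rm(i)] If $\mathcal O\supset X_\tau(Q)$ is open, then $\norm{e^{-i\tau H/\lambda}(e^{i\lambda v\cdot x}\psi)}_{L^2(\re^n\setminus\mathcal O)}=o(1)$.
\item[\rm(ii)] If $Q^*$ is disjoint from $\supp(g'-I)$, then uniformly for $\tau'$ between $0$ and $\tau$,
\[
\norm{e^{-i\tau'H/\lambda}(e^{i\lambda v\cdot x}\psi)-e^{i\lambda(v\cdot x-\tau'/2)}\psi(\cdot-\tau'v)}=o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By compactness and unitarity it suffices to treat a single smooth $\psi$ supported in a small neighborhood of $Q$. Note that $a^{-1}=g'$ on $B(R')$. In case (ii), Duhamel's formula bounds the difference by $|\tau|\norm{\triangle\psi}/(2\lambda)$.

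For (i), let $H'$ be the operator with coefficients $(g')^{-1}$. It does not depend on $L$. We apply the semiclassical Egorov theorem for bounded times, with Planck constant $1/\lambda$ (see \cite[Chapter 11]{Z}). It shows that $u'=e^{-i\tau'H'/\lambda}(e^{i\lambda v\cdot x}\psi)$ is $O(\lambda^{-\infty})$ in $H^2$ outside any fixed neighborhood of $X_{\tau'}(\supp\psi)$, uniformly for bounded $\tau'$. Since $H=H'$ on $B(R')$, \eqref{class} gives $\norm{(H-H')u'}=O(\lambda^{-\infty})$. Duhamel's formula then transfers the conclusion to $H$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

We construct metrics $g_k=g_{k-1}+(g_k^\sharp-I)$ inductively, starting from $g_0=I$ and $L_0=0$. Each will be $\e$-straight, and equal to $I$ on the slab $\{|x_2|\le1\}$ and outside $B(3L_k)$. The guides with even $k$ serve for Theorem~\ref{thm1}, and those with odd $k$ for Theorem~\ref{thm2}. To each even $k$ we assign a triple $(x_+,x_-,r)\in\mathbb Q^n\times\mathbb Q^n\times(\mathbb Q\cap(0,1))$, so that every triple occurs infinitely often. We usually omit the index $k$ from the data.

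{\bf Step 1: The data.} Let $g'=g_{k-1}$. Choose $R\ge\max(k,20L_{k-1})$, with $B(x_\pm,r)\subset B(R)$ if $k$ is even. This determines $v$.

Suppose $k$ is even. Every $g'$-geodesic from $x_+$ leaves $B(R)$ for good within a bounded time. The map from its initial direction to its final direction is therefore continuous on $S^{n-1}$. Since $g'$ is $\e$-straight, this map is homotopic to the identity, and hence surjective. So some geodesic from $x_+$ ends with a ray $\{sv+c_+:s\ge R\}$. Likewise, some geodesic through $x_-$ begins with a ray $\{sv+c_-:s\le-R\}$. This defines $c_\pm$, and numbers $\tau^0_\pm>0$ with $X_{\mp\tau^0_\pm}(\pm Rv+c_\pm)=x_\pm$. We require $\delta$ to be so small that $|c_\pm|\le1/\delta$ and
\begin{equation}\label{rays}
X_{\mp\tau_\pm^0}(\pm Rv+\eta)\in B(x_\pm,r/2)\qquad\text{if }|\eta-c_\pm|\le\delta.
\end{equation}
We take $f$ supported in $[-r/4,r/4]$ and depending only on $r$.

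If $k$ is odd, we take $c_\pm=0$ and a fixed $f$, independent of $k$, with $f(0)\ne0$.

In both cases we also require $\delta\le2^{-k}\e/C_*$, with $C_*\ge1$ from Lemma~\ref{lemA2}. Then $D$, $w$, $S$ and $s_0$ are chosen as before.

For even $k$ we put $\tau_\pm=\tau_\pm^0+s_0-R$ and
\[
Q_\pm=\{sv+\eta:|s\mp s_0|\le r/4,\ |\eta-c_\pm|\le\delta\}.
\]
The geodesics have Euclidean speed less than $2$, so \eqref{rays} implies
\begin{equation}\label{Qpm}
X_{\mp\tau_\pm}(Q_\pm)\subset B(x_\pm,r).
\end{equation}
For odd $k$ we put $\tau_\pm=0$ and $Q_0=\{sv+\eta:|s+s_0|\le2S,\ |\eta|\le\delta\}$. The translates of $Q_0$ along $v$ avoid $\supp(g'-I)$, because their points in $B(R)$ satisfy $|x_2|\le R\sin\theta+\delta<1$.

We shall apply Lemma~\ref{lemShort} with $(Q,\tau)=(Q_\pm,\mp\tau_\pm)$ or $(Q_0,2s_0)$. The set $\mathcal K$ consists of the restrictions to $Q$ of the amplitudes $e^{-i\lambda s}\Psi(f_t,\pm s_0,c_\pm)$, where $0\le t\le1/\delta$, $\delta\le\nu\le1/\delta$ and $|\xi|\le\delta^{-2}$. It is compact and independent of $L$. We choose $R'\ge\max(R+3D,s_0+2S)$ so that $B(R')$ contains the corresponding sets $Q^*$.

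{\bf Step 2: The radius.} We take $L=L_k$ so large that Lemmas~\ref{lemG} and \ref{lemA1} apply and:
\begin{itemize}
\item $L\ge D^k$, and the $O(L^{-2})$ terms in Lemma~\ref{lemG}(ii) are at most $1/L$ for $|\alpha|\le k$;
\item $|\pa^\alpha((g^\sharp)^{-1}-I)|\le\e$ for $|\alpha|\le1/\e$;
\item $\ell\le6.5L$ and $2s_0+\tau_++\tau_-\le\delta L$;
\item the $o(1)$ terms in Lemma~\ref{lemLap}, and in the above applications of Lemma~\ref{lemShort}, are at most $\delta$.
\end{itemize}
By Lemma~\ref{lemG}(i), $g_k=I$ on the slab and outside $B(3L_k)$. By Lemma~\ref{lemA2}, $g_k$ is $\e$-straight. So the induction continues.

The perturbations $g_k^\sharp-I$ have disjoint supports tending to infinity. Let $g=\lim g_k$ and $a=g^{-1}$. Statement (i) of the theorem holds by the choice of $L_k$ and Lemma~\ref{lemA2}. On the $k$-th support we have
\[
|x|\le3L_k,\qquad |g-I|\le CL_k^{-1+1/k},\qquad |\pa^\alpha g|\le(C_\alpha+1)L_k^{-1}\quad(1\le|\alpha|\le k).
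\]
For given $\mu$ and $\alpha$, finitely many guides affect only the constants. Hence Assumption~\ref{ass} holds. Finally, $H$ satisfies \eqref{class} for every $k$, so the estimates of every stage apply to this one operator.

{\bf Step 3: Noncompactness.} By taking adjoints and shrinking $U$ and $V$, we may suppose that $t>0$, $U=B(x_+,r)$ and $V=B(x_-,r)$ for one of our triples. Let $k\to\infty$ through the indices assigned to it. Then $\delta\to0$, while $f$ is fixed. Define $\lambda$ by
\[
\lambda t=\tau_++(\ell-2s_0)+\tau_-.
\]
Then $\nu\in[6/t,7/t]$, $\tau_\pm/\lambda\to0$ and $t_*\to t$. In particular Section~4 applies for large $k$. Put
\[
u_k=e^{i\tau_+H/\lambda}\Psi(f,s_0,c_+),\qquad
u_k'=e^{-i\tau_-H/\lambda}\Psi(1_{[-r/4,r/4]}f_{t_*},-s_0,c_-).
\]
Both have norm at most one. By \eqref{quasi}, the two packets are within $\delta$ of their restrictions to $Q_+$ and $Q_-$. So \eqref{Qpm} and Lemma~\ref{lemShort}(i) give
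\[
\norm{u_k-1_Uu_k}\le2\delta,\qquad\norm{u_k'-1_Vu_k'}\le2\delta.
\]
Together with \eqref{lap}, this yields
\begin{equation}\label{echo}
\bigl|\jap{1_Ve^{-itH}1_Uu_k,u_k'}\bigr|\longrightarrow\int_{-r/4}^{r/4}|f_t(s)|^2ds.
\end{equation}
The limit is positive, since $f_t$ is real analytic and not identically zero.

On the other hand, $\Psi(f,s_0,c_+)$ vanishes on $B(R)$, and $R\ge k$. So for $\psi\in C_0^\infty(\re^n)$ and large $k$,
\[
|\jap{u_k,\psi}|\le\norm{e^{-i\tau_+H/\lambda}\psi-\psi}\le\frac{\tau_+}\lambda\norm{H\psi}\longrightarrow0.
\]
Thus $u_k\to0$ weakly, and \eqref{echo} shows that $1_Ve^{-itH}1_U$ is not compact. In particular it is not a Hilbert--Schmidt operator. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Fix $\sigma>0$, a ball $V$ and $m\in\mathbb N$. The set of $u\in L^2(U)$ with $\norm{e^{-itH}u}_{H^\sigma(V)}\le m$ is closed. If it had an interior point, $e^{-itH}$ would be bounded from $L^2(U)$ to $H^\sigma(V)$. Then $1_Ve^{-itH}1_U$ would be compact by Rellich's theorem, contrary to Theorem~\ref{thm1}. We conclude by applying Baire's theorem to the countably many such sets with rational $\sigma$ and rational balls $V$.
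\end{proof}

\section{Proof of Theorem~\ref{thm2}}

Now let $k\to\infty$ through odd integers. Then $c_\pm=0$, $\xi=0$, $\delta\to0$, and $f$ is fixed. We use the unit vectors $u_k=\Psi(f,s_0,0)$.

(i) Fix $m\in\mathbb N$ and take $\lambda=m\ell/T$. Then $\nu\in[6m/T,7m/T]$, so Section~4 applies for large $k$. By \eqref{quasi} and \eqref{F}, $\Psi(f_{t'},-s_0,0)$ is within $2\delta$ of its restriction to $Q_0$ for $0\le t'\le T$. Lemma~\ref{lemShort}(ii) therefore gives
\[
\norm{e^{-i\tau H/\lambda}\Psi(f_{t'},-s_0,0)-e^{-i\lambda\tau/2}\Psi(f_{t'},\tau-s_0,0)}\le5\delta,\qquad0\le\tau\le2s_0.
\]
We apply \eqref{lap} and this estimate alternately. For $j=1,\dots,m$, $|\sigma|\le s_0$ and $t=jT/m+(\sigma-s_0)/\lambda$, we obtain
\begin{equation}\label{many}
\norm{e^{-itH}u_k-e^{i\vartheta}\Psi_{j,\sigma}}\le(8m+2T)\delta,\qquad\Psi_{j,\sigma}=\Psi(f_{jt_*},\sigma,0),
\end{equation}
with some real $\vartheta$.

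Choose $r\in(0,1)$ so that $|\chi|$ has a positive lower bound on $B(2r)$. The function $t'\mapsto\norm{f_{t'}}_{L^2(-r/2,r/2)}$ is continuous and positive on $[0,T]$. Using \eqref{quasi}, we get $\norm{\chi\Psi_{j,\sigma}}\ge b$ for $|\sigma|\le r/2$ and large $k$. Here $b>0$, like $b'$ and $C$ below, depends only on $\chi$, $f$ and $T$.

Write $\chi\Psi_{j,\sigma}=e^{i\lambda s}G$. Then $\norm G+\norm{\pa_sG}\le C$, and the identity
\[
i\lambda e^{i\lambda s}G=\pa_s(e^{i\lambda s}G)-e^{i\lambda s}\pa_sG
\]
gives $\norm{\chi\Psi_{j,\sigma}}_{H^{-1}}\le C/\lambda$. By interpolation, $\norm{\chi\Psi_{j,\sigma}}_{H^{-1/2}}\le C\lambda^{-1/2}$. So for large $k$ and $|\sigma|\le r/2$, \eqref{many} implies
\[
\norm{\chi e^{-itH}u_k}_{H^{1/2}}\ge\frac{|\jap{\chi e^{-itH}u_k,\chi\Psi_{j,\sigma}}|}{\norm{\chi\Psi_{j,\sigma}}_{H^{-1/2}}}\ge b'\lambda^{1/2}
\]
with $b'>0$. This holds on $m$ disjoint subintervals of $[0,T]$, each of length $r/\lambda$. Hence the left-hand side of \eqref{kato} is at least $mr(b')^2$ for $u=u_k$. Since $m$ is arbitrary, \eqref{kato} is false.

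(ii) Take $\lambda=(\ell-2s_0)/T$, so that $t_*=T$. Choose $s_1$ with $\norm{f_t}_{L^2(-s_1,s_1)}\ge3/4$ for $0\le t\le T$. Let
\[
K_t=\{|s-s_0-\lambda t|\le s_1,\ |\eta|\le\delta\}
\]
in the coordinates along $\gamma$. This set has volume at most $Cs_1\delta^{n-1}$. By \eqref{during}, \eqref{quasi} and \eqref{F}, for large $k$ we have $\norm{e^{-itH}u_k}_{L^2(K_t)}\ge1/2$ for all $t\in[0,T]$. H\"older's inequality gives
\[
\inf_{0\le t\le T}\norm{e^{-itH}u_k}_{L^q}\ge\tfrac12\,(Cs_1\delta^{n-1})^{1/q-1/2},
\]
which tends to infinity if $q>2$. \qed

\appendix
\section{Classical trajectories}

We first show that a nearly straight geodesic cannot follow a guide for long.

\begin{lem}\label{lemA1}
The following holds for large $L$. Let $x(\tau)$ be a smooth curve, defined on an interval, with $|\dot x-e|\le1/10$ for a fixed Euclidean unit vector $e$. Suppose it is a unit speed geodesic of $g^\sharp$ while $R<|x|<20L$. Then it spends a time at most $C\delta L$ in $\Omega$.
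\end{lem}

\begin{proof}
{\bf Step 1: Reduction to four intervals.} Since $e\cdot\dot x\ge9/10$, the times spent in a ball of radius $\rho$ lie in an interval of length at most $3\rho$. Let $I_0\subset I_1$ be the smallest intervals containing the times spent in $B(R')$ and in $B(3L)$, respectively. Then $|I_0|=O(1)$, and $|x|<20L$ on $I_1$. So $x$ is a $g^\sharp$-geodesic on each of the at most two components of $I_1\setminus I_0$.

On such a component $y(\tau)$ is convex. Indeed, where $y>-L$, the geodesic equation and Lemma~\ref{lemG}(iii) give
\begin{equation}\label{geo}
\ddot y=J(\pa_yJ)\dot s^2=\frac{\pa_yJ}{J}\,(1-\dot y^2-|\dot z|^2)\ge0.
\end{equation}
Where $y<-2D$ the curve is straight, and the signed distance to the boundary of a convex set is a convex function. Also, the times with $|z|\le2D$ form an interval, because the curve is straight where $|z|>2D$.

It follows that the times outside $I_0$ spent in $\Omega$ form at most four intervals, on each of which $y$ is monotone and convex. Let $I'$ be one of them. Since $\Omega\cap\{s=0\}\subset B(R')$, the function $c(s(\tau))$ is smooth on $I'$. Using $|\dot s|\le2$, we get
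\begin{equation}\label{drift}
\Bigl|\frac d{d\tau}c(s(\tau))\Bigr|\le\frac{4}{\delta\ell}\le\frac1{\delta L}.
\end{equation}

{\bf Step 2: Negligible times.} If $|\dot z|\ge1/2$ at some time, then $z$ always moves in a fixed direction with speed at least $3/10$. The time in $\Omega$ is then $O(1)$, and we are done. So assume $|\dot z|<1/2$ throughout. The times in $I'$ with $|\dot y|\ge1/2$ have measure at most $8D$. The times with $\omega(s)<1$ have measure $O(1)$, since $\Omega\cap\{\omega<1\}$ is covered by three balls of radius $O(1)$. Let $\mathcal T$ be the remaining part of $I'$.

{\bf Step 3: The main estimate.} Let $c_1(s)$ be the $y$-component of $c(s)$. For $L\ge D\delta^{-2}$, \eqref{geo}, \eqref{slope} and Lemma~\ref{lemG}(iii) show that on $\mathcal T$,
\[
\ddot y\ge\frac1{4\delta^2L^2},\qquad\text{and}\qquad\ddot y\ge\frac D{4\delta^2L^2}\quad\text{if }|y-c_1(s)|\ge1.
\]
Since $\dot y$ is nondecreasing, the set where $\ddot y\ge b_1$ and $|\dot y|\le b_2$ has measure at most $2b_2/b_1$. We cover $\mathcal T$ by four subsets.
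\begin{itemize}
\item The subset where $|\dot y|\le2/(\delta L)$ has measure at most $16\delta L$.
\item The subset where $|\dot y|>2/(\delta L)$ and $|y-c_1(s)|<1$ has measure at most $2\delta L$. Indeed, the first condition defines a subinterval of $I'$. By \eqref{drift}, $y-c_1(s)$ is monotone there with speed at least $1/(\delta L)$.
\item The subset where $|\dot y|\le D/(\delta L)$ and $|y-c_1(s)|\ge1$ has measure at most $8\delta L$.
\item The subset where $|\dot y|>D/(\delta L)$ has measure at most $4\delta L$, since $y$ is monotone and $|y|\le2D$.
\end{itemize}
The total time in $\Omega$ is therefore at most $120\,\delta L+O(1)$, uniformly over all such curves.
\end{proof}

\begin{lem}\label{lemA2}
There is $C_*\ge1$, depending only on $n$, with the following property. Let $g=I+\sum_k(g_k^\sharp-I)$ be a finite or infinite sum of guides with $R_{k+1}\ge20L_k$. Suppose that Lemmas~\ref{lemG} and \ref{lemA1} apply to each guide, with the $O(L_k^{-2})$ terms at most $1/L_k$ for $|\alpha|=1$. If $|g^{-1}-I|\le\e\le1/100$ and $C_*\sum_k\delta_k\le\e$, then $g$ is $\e$-straight.
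\end{lem}

\begin{proof}
Let $x(\tau)$ be a unit speed geodesic, and consider an interval containing $0$ on which $|\dot x-\dot x(0)|\le2\e$. There $|\dot x-e|\le3\e<1/10$, where $e=\dot x(0)/|\dot x(0)|$. Since $g=g_k^\sharp$ on $\{R_k<|x|<20L_k\}$, Lemma~\ref{lemA1} applies to every guide. By Lemma~\ref{lemG}(ii), $|\ddot x|\le C/L_k$ on $\supp(g_k^\sharp-I)$, and $\ddot x=0$ outside these supports. So over this interval
\[
\int|\ddot x|\,d\tau\le\sum_k\frac C{L_k}\cdot C\delta_kL_k\le C_*\sum_k\delta_k\le\e.
\]
The bound $2\e$ thus improves to $\e$. By continuity, it holds for all $\tau\in\re$.
\end{proof}

\end{document}
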